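\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\DD}{{\mathbb D}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\FF}{{\mathcal F}}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SO}{SO}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Local and global isometries of Lempert manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A.~Edigarian \cite{E1} proved that the domains $\bL_n$ of Ghosh and Zwonek are Lempert domains, so that their complex structure singles out one invariant distance. We show that on any Lempert manifold this distance in turn determines the complex structure, up to partial conjugation. Every distance-preserving map between open subsets of Lempert manifolds of equal dimension has the form $(z,w)\mapsto(z,\bar w)$ in suitable holomorphic coordinates. A globally defined one becomes biholomorphic after conjugating a Cartesian factor. No convexity, boundary regularity or differentiability is assumed.
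\end{abstract}

\maketitle

\section{Introduction}
A connected complex manifold $X$ carries two extremal invariant functions. Let $\DD$ be the unit disc, $\TT$ its boundary and $\rho$ the Poincar\'e distance, with $\rho(0,\sigma)=\tanh^{-1}|\sigma|$. The \emph{Lempert function} and the \emph{Carath\'eodory pseudodistance} are
\begin{align*}
\ell_X(x,y)&=\inf\{\rho(0,\sigma):\phi\in\OO(\DD,X),\ \phi(0)=x,\ \phi(\sigma)=y\},\\
c_X(x,y)&=\sup\{\rho(f(x),f(y)):f\in\OO(X,\DD)\}
\end{align*}
(see \cite{JP}). We call $X$ a \emph{Lempert manifold} if it is taut and $c_X=\ell_X$. The common value $d_X$ is then also the Kobayashi distance.

By Lempert's theorem \cite{Lem}, bounded convex domains have this property, but the class is much larger. It contains the symmetrized bidisc \cite{AY} and the tetrablock \cite{EKZ}, which cannot be exhausted by domains biholomorphic to convex ones. Edigarian \cite{E1} showed that it contains the whole family $\bL_n$ of \cite{GZ}. The pentablock and the hexablock \cite{E4}, and the bounded $\CC$-convex domains with $C^1$ boundary \cite{G2}, were added recently.

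How much of the complex structure can be recovered from the metric space $(X,d_X)$? Complex conjugation preserves the distance, and so does the map $(z,w)\mapsto(z,\bar w)$ of the bidisc. It is conjectured that products are the only obstruction, that is, that Kobayashi isometries between manifolds which are not Cartesian products are holomorphic or antiholomorphic (see \cite{SV}, \cite{GS} and the discussion in \cite{CZ}).

Seshadri and Verma \cite{SV} proved this for isometries of strongly pseudoconvex domains which are $C^1$ up to the boundary. Gaussier and Seshadri \cite{GS} settled strongly convex domains, and Antonakoudis \cite{An} treated strictly convex domains and Teichm\"uller spaces. For bounded symmetric domains see \cite{KS}, \cite{Ha}. Without strict convexity real geodesics may branch and isometric discs need not be holomorphic, and the problem has been studied case by case. There are results for the diamond \cite{CZ}, \cite{E2}, for the symmetrized bidisc \cite{E3}, and for two-dimensional Lempert manifolds with a finite universal set of Carath\'eodory extremals \cite{Ch}, \cite{G1}.

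Our main result covers all Lempert manifolds, and it applies already to germs. By an \emph{isometry} we mean any map $F$ with $d_Y(F(x),F(y))=d_X(x,y)$. The conjugate of a complex manifold $M$ is denoted by $\overline M$.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be Lempert manifolds of dimension $n$, let $U\subset X$ be a domain, and let $F:U\to Y$ be an isometry.

{\rm(a)} Near every point of $U$ there are holomorphic coordinates $(z,w)\in\CC^k\times\CC^{n-k}$, and near its image there are holomorphic coordinates on $Y$, in which
$$
F(z,w)=(z,\bar w).
$$
The Kobayashi--Royden length of a tangent vector $(\dot z,0)$ does not depend on $w$, and that of $(0,\dot w)$ does not depend on $z$.

{\rm(b)} If $U=X$, then $X$ is biholomorphic to a product $X_+\times X_-$ of Lempert manifolds, one of which may be a point, in such a way that $F:X_+\times\overline{X_-}\to Y$ is biholomorphic. In particular, if $X$ is not a product of manifolds of positive dimension, then $F$ is holomorphic or antiholomorphic.
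\end{theorem}

Conversely, every map as in (b) is an isometry, by the product property. Some of the results quoted above allow different dimensions. In our generality this is impossible, since $z\mapsto(z,|z|)$ is an isometry from $\DD$ to $\DD^2$.

Since $X$ has no linear structure and no boundary to work with, the proof rests on the convexity of the set $\OO(X,\DD)$. In Section 2 we show that geodesics tangent to exposed points of the indicatrix never branch. Section 3 deduces that $F$ is smooth. In Section 4 we complexify these geodesics and prove that the two complex structures commute. Section 5 integrates the resulting splitting of the tangent bundle, and Section 6 contains applications.

\section{Complex geodesics in exposed directions}
Let $X$ be a Lempert manifold and $d=d_X$. We first recall some standard consequences of the definition (see \cite{JP}, \cite{NZ}).

A \emph{complex geodesic} is a map $\phi\in\OO(\DD,X)$ which has a \emph{left inverse}, that is, some $f\in\OO(X,\DD)$ with $f\circ\phi=\id$. By tautness and Montel's theorem, any two points lie on a complex geodesic. Letting the points merge, one finds a complex geodesic in every tangent direction. Hence the Kobayashi--Royden and Carath\'eodory--Reiffen metrics are one continuous family of norms $\kappa:TX\to[0,\infty)$, and $d$ is the associated length distance. Every holomorphic disc with $\kappa(\phi'(0))=1$ is a complex geodesic.

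The discs with centre in a given compact set form a compact family, so closed $d$-balls are compact. They are holomorphically convex, and holomorphic functions separate points. Thus $X$ is Stein, and we regard it as a closed submanifold of some $\CC^N$.

For $f\in\OO(X,\DD)$ let $\hat f$ be the function $\Re df$ on the manifold $TX$. For a unit vector $v\in T_xX$ put
$$
\FF_v=\{f\in\OO(X,\DD):f(x)=0,\ df(v)=1\}.
$$
This set is compact and convex. By the Schwarz lemma it is the set of left inverses of any disc $\phi$ with $\phi'(0)=v$.

\begin{lemma}\label{lem:sub}
The one-sided directional derivative of $\kappa:TX\to\RR$ at $v$ is the support function of the compact convex set
$$
\partial\kappa(v)=\{d\hat f_v:f\in\FF_v\}\subset T_v^*(TX).
$$
In particular, $\partial\kappa(v)$ depends only on $\kappa$ and the smooth structure, and the real functionals supporting the unit ball of $T_xX$ at $v$ are exactly the $\Re df_x$ with $f\in\FF_v$.
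\end{lemma}
\begin{proof}
We have $\kappa=\max\hat f/(1-|f|^2)$, the maximum being taken over the compact family of all $f\in\OO(X,\DD)$ with $f(x)=0$. At $v$ it is attained exactly on $\FF_v$, and for these $f$ the denominator has zero differential at $x$. Now apply Danskin's rule: the directional derivative of a maximum of a $C^1$-compact family is the maximum of the derivatives of the functions which attain it.
\end{proof}

A unit vector $v\in T_xX$ is \emph{exposed} if some real linear functional attains its maximum on the closed unit ball only at $v$. By Straszewicz's theorem \cite[\S18]{Ro} this ball is the closed convex hull of its exposed points. The averaging argument in part (a) below is due to Nikolov and Zwonek \cite{NZ}. For the relation between left inverses and real geodesics compare \cite{CZ}.

\begin{lemma}\label{lem:exp}
Let $v\in T_xX$ be exposed.

{\rm(a)} There is exactly one $\phi_v\in\OO(\DD,X)$ with $\phi_v'(0)=v$. It depends continuously on the exposed vector $v$.

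{\rm(b)} Every unit vector tangent to $\phi_v(\DD)$ is exposed.

{\rm(c)} If $d(\phi_v(a),y)+d(y,\phi_v(b))=\rho(a,b)$, then $y\in\phi_v([a,b])$, where $[a,b]$ is the hyperbolic segment.
\end{lemma}
\begin{proof}
(a) Suppose that two discs with derivative $v$ satisfy $\phi-\psi=u\zeta^m+\dots$ in a chart, where $u\ne0$ and $m\ge2$. Take $f\in\OO(X,\DD)$ with $f(x)=0$ and $0<r<1$, and put $A(\zeta)=f(\phi(r\zeta))$, $B(\zeta)=f(\psi(r\zeta))$. The functions
$$
\frac{A+B}2\pm\frac{\zeta^{m-1}+\zeta^{1-m}}4\,(A-B)
$$
are holomorphic near $\overline\DD$ and vanish at $0$. On $\TT$ their values are convex combinations of those of $A$ and $B$. Hence $|df(rv\pm r^mu/4)|\le1$. It follows that $\kappa(v\pm u/4)\le1$, which is impossible for an exposed $v$. Continuity follows from uniqueness and tautness.

(b) Write $\phi=\phi_v$ and choose $f\in\FF_v$ such that $\Re df_x$ exposes $v$. We claim that
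\begin{equation}\label{eq:star}
d(x,y)=\rho(0,f(y))\quad\Longrightarrow\quad y=\phi(f(y)).
\end{equation}
Indeed, for $y\ne x$ take a complex geodesic $\chi$ with $\chi(0)=x$ and $\chi(f(y))=y$. Then $f\circ\chi=\id$, so $\chi'(0)=v$ and $\chi=\phi$.

Let $a\ne0$, and let $u$ be a unit vector at $\phi(a)$ with $df(u)=1-|a|^2$. Take a complex geodesic $\chi$ with $\chi(a)=\phi(a)$ and $(1-|a|^2)\chi'(a)=u$. Again $f\circ\chi=\id$. If $\zeta$ lies beyond $a$ on the radius through $a$, then
$$
\rho(0,\zeta)\le d(x,\chi(\zeta))\le\rho(0,a)+\rho(a,\zeta)=\rho(0,\zeta).
$$
By \eqref{eq:star} and the identity principle, $\chi=\phi$. So $\Re df$ exposes the vector $(1-|a|^2)\phi'(a)$, and its unimodular multiples are exposed too.

(c) By (b) we may assume that $a=0$. Since $f$ does not increase distances, $f(y)\in[0,b]$ and $d(x,y)=\rho(0,f(y))$. Apply \eqref{eq:star}.
\end{proof}

\section{The smoothness of isometries}
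From now on $F:U\to Y$ is as in Theorem~\ref{thm:main}. It is locally bi-Lipschitz, and $F(U)$ is open by invariance of domain. Hence everything we prove applies to $F^{-1}$ as well.

\begin{lemma}\label{lem:line}
For every compact $K\subset U$ there is $\delta>0$ with the following property. If $v$ is an exposed vector at a point of $K$, then there is a complex geodesic $\psi$ of $Y$ such that $F(\phi_v(t))=\psi(t)$ for $t\in[-\delta,\delta]$.
\end{lemma}
\begin{proof}
Choose $\delta$ so that the closed balls of radius $3\rho(0,\delta)$ centred in $K$ and in $F(K)$ lie in $U$ and in $F(U)$, respectively. Take a complex geodesic $\psi$ with $\psi(\pm\delta)=F(\phi_v(\pm\delta))$, and apply Lemma~\ref{lem:exp}(c) to the points $F^{-1}(\psi(t))$.
\end{proof}

These curves need not form foliations, so Journ\'e's regularity lemma \cite{Jo} is not available. We prove a substitute by the compactness and iteration method familiar from Schauder theory. Here $e_1,\dots,e_p$ is the standard basis of $\RR^p$, and $B_r$ is the ball of radius $r$ about $0$.

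\begin{lemma}\label{lem:reg}
Let $u$ be a Lipschitz function near $0\in\RR^p$. Let $\Gamma$ be a family of smooth curves defined on $[-\delta,\delta]$ such that, for each $m$, the maps $\gamma$ and $u\circ\gamma$ are bounded in $C^m$ uniformly in $\gamma\in\Gamma$. Assume that for every $\varepsilon>0$, every $x$ close enough to $0$ and every $j$ there is $\gamma\in\Gamma$ with $\gamma(0)=x$ and $|\gamma'(0)-e_j|<\varepsilon$. Then, for each $m\ge2$, the function $u$ is of class $C^{m-1}$ near $0$.
\end{lemma}
\begin{proof}
We claim that there are $C$, $\theta\in(0,1)$ and $\varepsilon>0$, depending only on $m$ and $p$, with the following property. Let $w$ be Lipschitz on $B_1$ with $|w|\le1$. Suppose that for each $y\in B_{1/2}$ and each $j$ there is a curve $\gamma:[-\frac14,\frac14]\to B_1$ with
$$
\gamma(0)=y,\qquad|\gamma'-e_j|\le\varepsilon,\qquad|(w\circ\gamma)^{(m)}|\le\varepsilon.
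$$
Then there is a polynomial $P$ of degree less than $m$, with coefficients bounded by $C$, such that $|w-P|\le\theta^{m-1/2}$ on $B_\theta$.

Indeed, the one-variable interpolation inequality bounds $(w\circ\gamma)'(0)$. For small $\varepsilon$ this bounds the gradient of $w$ at every point of $B_{1/2}$ where it exists. So a sequence of such functions with $\varepsilon\to0$ has a subsequence converging uniformly on $B_{1/2}$. On a fixed small cube about $0$ the limit is bounded by $1$ and is a polynomial of degree less than $m$ in each variable. Its Taylor polynomial of total degree $m-1$ therefore has coefficients at most $C$ and approximates it within $C\theta^m$ on $B_\theta$, where $C=C(m,p)$. Fix $\theta$ so that $B_\theta$ lies in the cube and $C\theta^{1/2}<1/2$. The claim follows by contradiction.

Let $r_0$ and $|x|$ be small, put $r_k=\theta^kr_0$, and choose $M\ge1$ with $|u|\le Mr_0^{m-1/2}$. We construct polynomials $P_0=0,P_1,\dots$ of degree less than $m$ such that
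\begin{equation}\label{eq:camp}
|u-P_k|\le Mr_k^{m-1/2}\quad\text{on }x+B_{r_k},
\end{equation}
and such that the coefficients of $P_{k+1}-P_k$, expanded at $x$, are at most $CMr_k^{1/2}$. If $P_0,\dots,P_k$ are given, the coefficients of $P_k$ are at most $CM/(1-\theta^{1/2})$. Put
$$
w(y)=M^{-1}r_k^{1/2-m}(u-P_k)(x+r_ky).
$$
Along the curves $t\mapsto(\gamma(r_kt)-x)/r_k$, $\gamma\in\Gamma$, the $m$-th derivative of $w$ is at most $C'r_k^{1/2}$, and the velocity varies by at most $C'r_k$. Here $C'$ is independent of $k$, $x$, $r_0$ and $M$. So the claim applies once $r_0$ and $|x|$ are small, and we put $P_{k+1}=P_k+Mr_k^{m-1/2}P((\cdot-x)/r_k)$.

Thus \eqref{eq:camp} holds for all $k$ and all $x$ near $0$. By Campanato's characterization of H\"older spaces through polynomial approximation \cite{Ca}, $u$ is of class $C^{m-1,1/2}$ near $0$.
\end{proof}

\begin{prop}\label{prop:smooth}
The map $F$ is a $C^\infty$ diffeomorphism onto $F(U)$, and $dF$ preserves $\kappa$.
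\end{prop}
\begin{proof}
Fix $x_0\in U$ and take a real chart centred at $x_0$ in which $e_1,\dots,e_{2n}$ are exposed at $x_0$. Let the functional $\xi$ expose $e_j$. At a nearby point $x$ choose an exposed vector at which $\xi$ is within $|x-x_0|$ of its maximum on the unit ball. By the continuity of $\kappa$ these vectors tend to $e_j$ as $x\to x_0$.

By Lemma~\ref{lem:line}, tautness and the Cauchy estimates, the curves $t\mapsto\phi_v(t)$ satisfy the assumptions of Lemma~\ref{lem:reg} for each component of $F$. So $F$ is smooth, and so is $F^{-1}$. Finally, $\kappa$ is the derivative of $d$.
\end{proof}

For comparison, the theorem of Matveev and Troyanov \cite{MT} for general Lipschitz Finsler metrics gives $F\in C^{1,1}$.

\section{The two complex structures}
We now identify $U$ with $F(U)$. Then $U$ carries one metric $\kappa$ and two smooth integrable complex structures, $J$ from $X$ and $J'$ from $Y$. Multiplication of tangent vectors by complex numbers always refers to $J$. The metric is invariant under $e^{sJ}$ and $e^{sJ'}$.

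An exposed vector $v\in TU$ determines complex geodesics $\phi_v$ of $X$ and $\psi_v$ of $Y$. By Lemma~\ref{lem:line},
\begin{equation}\label{eq:line}
\phi_v(t)=\psi_v(t)\quad\text{for small real }t.
\end{equation}
Here and below, ``small'' is uniform when the base point of $v$ stays in a compact subset of $U$. The next proof follows the idea of Forelli's theorem on functions with holomorphic slices.

\begin{lemma}\label{lem:bidisc}
For every exposed $v\in TU$ there is $\Phi_v\in\OO(\DD^2,X)$, depending continuously on $v$, such that
\begin{equation}\label{eq:bidisc}
\Phi_v(e^{is}\zeta,e^{-is}\zeta)=\phi_{e^{sJ'}v}(\zeta),\qquad s\in\RR,\ \zeta\in\DD,
\end{equation}
and $\Phi_v(z,\bar z)=\psi_v(z)$ for small $z$.
\end{lemma}
\begin{proof}
Near $0$, $\psi_v$ is a smooth map into $U\subset\CC^N$. Let $P_k(z,\bar z)$ be its homogeneous Taylor polynomials. By \eqref{eq:line} we have $\psi_v(e^{is}t)=\phi_{e^{sJ'}v}(t)$, so $P_k(e^{is},e^{-is})$ is the $k$-th Taylor coefficient of $\phi_{e^{sJ'}v}$. Tautness and homogeneity give $|P_k|\le C_rr^{-k}$ on $\TT^2$ for every $r<1$.

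Hence $\Phi_v=\sum P_k(z,w)$ converges on $\DD^2$ and satisfies both identities. It maps the real hypersurface $|z|=|w|$ into $X$, and therefore it maps $\DD^2$ into $X$. Continuity in $v$ follows from \eqref{eq:bidisc}, Lemma~\ref{lem:exp}(a) and the maximum principle.
\end{proof}

Put $m_v(\zeta)=(\partial_z\Phi_v-\partial_w\Phi_v)(\zeta,\zeta)$. Differentiating the two identities of the lemma we get
\begin{equation}\label{eq:m}
\frac d{ds}\Big|_{s=0}\phi_{e^{sJ'}v}(\zeta)=i\zeta m_v(\zeta),\qquad J'\phi_v'(t)=i\,m_v(t),
\end{equation}
the second for small real $t$.

\begin{prop}\label{prop:comm}
The structures $J$ and $J'$ commute.
\end{prop}
\begin{proof}
Write $J'=A+B$ with $A$ complex linear and $B$ antilinear. Since exposed vectors span each tangent space, it suffices to show that $Bv=0$ for an exposed $v\in T_xU$. Let $\phi=\phi_v$.

Let $G$ be the compact Lie group of real linear isometries of $(T_xU,\kappa)$. Its Lie algebra contains the operators
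$$
J'_\theta=e^{-i\theta}J'e^{i\theta}=A+e^{-2i\theta}B.
$$
For fixed $\zeta$, the function $g\mapsto\phi_{gv}(\zeta)$ is continuous on $G$. By \eqref{eq:m},
$$
\frac d{ds}\Big|_{s=0}\phi_{\exp(sJ'_\theta)gv}(\zeta)=ie^{-i\theta}\zeta\,m_{e^{i\theta}gv}(e^{-i\theta}\zeta).
$$
This derivative along a right-invariant vector field is continuous in $g$. It is therefore also the distributional derivative, and so it respects every linear relation among the fields $J'_\theta$. Consequently its value $W_\theta(\zeta)$ at $g=\id$ has the form
$$
W_\theta=W^0+e^{-2i\theta}W^-+e^{2i\theta}W^+,
$$
where $W^0$ and $W^\pm$ are holomorphic and vanish at $0$.

For small $\zeta=te^{i\theta}$ the second formula in \eqref{eq:m} gives $W_\theta(\zeta)=J'(\zeta\phi'(\zeta))$. Thus
$$
J'(\zeta\phi'(\zeta))=W^0(\zeta)+\bar\zeta\,\frac{W^-(\zeta)}{\zeta}+\frac{\zeta W^+(\zeta)}{\bar\zeta}.
$$
The left side and the first two terms on the right are smooth. So the holomorphic map $\zeta W^+$ is a smooth multiple of $\bar\zeta$, and its Taylor series vanishes. Hence $J'(\zeta\phi')$ is an affine function of $\bar\zeta$ with holomorphic coefficients.

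By Lemma~\ref{lem:exp}(b) the same holds in the coordinate $(\zeta-a)/(1-\bar a\zeta)$, for every small $a$. In this coordinate the radial vector field is a positive constant multiple of $(\zeta-a)(1-\bar a\zeta)\,\partial_\zeta$. Put $\alpha=A\phi'$ and $\beta=B\phi'$. After multiplying by $1-a\bar\zeta$ we obtain
$$
\partial_{\bar\zeta}^2\Big[(\zeta-a)(1-\bar a\zeta)(1-a\bar\zeta)\,\alpha(\zeta)+(\bar\zeta-\bar a)(1-a\bar\zeta)^2\beta(\zeta)\Big]=0
$$
for all small $a$ and $\zeta$. At $\zeta=0$ the left side is a polynomial in $a$ and $\bar a$ in which the coefficient of $a^2\bar a$ is $-2\beta(0)$. Therefore $Bv=0$.
\end{proof}

It follows that $S=-JJ'$ is an involution which preserves $\kappa$, and
$$
TU=E_+\oplus E_-,\qquad E_\pm=\ker(J'\mp J),
$$
is a smooth splitting into complex subbundles. We write $u_\pm=\frac12(u\pm Su)$ for the components of a vector. They satisfy $\kappa(u_\pm)\le\kappa(u)$. Replacing $Y$ by $\overline Y$ interchanges $E_+$ and $E_-$, so every statement below remains true with the signs reversed.

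\begin{definition}
A \emph{horizontal disc} is a germ $\chi:(\CC,0)\to U$ which is tangent to $E_+$ and is the germ both of a complex geodesic of $X$ and of a complex geodesic of $Y$.
\end{definition}

\begin{lemma}\label{lem:hor}
Every extreme point of the unit ball of a fibre of $E_+$ equals $\chi'(0)$ for some horizontal disc $\chi$.
\end{lemma}
\begin{proof}
Let $v$ be exposed. We first show that
\begin{equation}\label{eq:tang}
\partial_z\Phi_v\in E_+,\qquad\partial_w\Phi_v\in E_-
\end{equation}
at all small $(z,w)$. At a real point $(t,t)$ the sum of the two derivatives is $\phi_v'(t)$, and by \eqref{eq:m} their difference is $S\phi_v'(t)$. So \eqref{eq:tang} holds there.

For $\tau\in\TT^2$ the vector $\tau v=\tau_1v_++\tau_2v_-$ is exposed, and \eqref{eq:bidisc} says that $\Phi_v(\tau_1\zeta,\tau_2\zeta)=\phi_{\tau v}(\zeta)$. Hence $\Phi_{\tau v}(z,w)=\Phi_v(\tau_1z,\tau_2w)$, and \eqref{eq:tang} holds at all small points with $|z|=|w|$.

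If $\mu\in\aut(\DD)$ has small $\mu(0)$, then $\psi_v\circ\mu=\psi_{v'}$ for an exposed $v'$. We have $\Phi_{v'}(z,w)=\Phi_v(\mu(z),\overline{\mu(\bar w)})$, because both sides agree for small $w=\bar z$. Given a small $(z_0,w_0)$, let $\mu(0)$ be the hyperbolic midpoint of $z_0$ and $\bar w_0$. Then $(z_0,w_0)$ corresponds to a small point with $|z|=|w|$, and \eqref{eq:tang} is proved.

By \eqref{eq:tang} the map $\Phi_v(z,\bar w)$ is $J'$-holomorphic near $0$. Let $\Psi_v\in\OO(\DD^2,Y)$ be given by Lemma~\ref{lem:bidisc} with $X$ and $Y$ interchanged. For small real $t$,
$$
\Psi_v(\tau_1t,\bar\tau_2t)=\psi_{\tau v}(t)=\phi_{\tau v}(t)=\Phi_v(\tau_1t,\tau_2t).
$$
So $\Psi_v(z,w)=\Phi_v(z,\bar w)$ near $0$. Thus the discs $\Phi_v(\cdot,0)$ in $X$ and $\Psi_v(\cdot,0)$ in $Y$ have derivative $v_+$ at $0$, and for small arguments they agree and are tangent to $E_+$.

The unit ball of $E_+$ is the closed convex hull of the vectors $v_+$ with $v$ exposed. Each of its extreme points is therefore a limit of such vectors. By tautness we can pass to the limit in both discs.
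\end{proof}

\section{The product structure}
For sections $v$ of $E_+$ and $u$ of $E_-$ put
$$
\nabla_vu=[v,u]_-,\qquad\nabla_uv=[u,v]_+.
$$
These are the Bott partial connections. They are tensorial in the subscript, although we do not yet know that $E_\pm$ are involutive. They define parallel transport in $E_-$ along curves tangent to $E_+$, and in $E_+$ along curves tangent to $E_-$. The expression $L(u,u')=[u,u']_+$ is a tensor on $E_-$.

\begin{lemma}\label{lem:bott}
The connections commute with $J$, and $L(Ju,Ju')=L(u,u')$. Along a horizontal disc $\chi(\zeta)$, a section $u$ of $E_-$ is holomorphic in $\chi^*TX$ if $\nabla_{\bar\zeta}u=0$, and holomorphic in $\chi^*TY$ if $\nabla_\zeta u=0$.
\end{lemma}
\begin{proof}
For sections $v$ of $E_+$ and $u$ of $E_-$, the vanishing of the two Nijenhuis tensors reads
\begin{align*}
[Jv,Ju]-[v,u]-J[Jv,u]-J[v,Ju]&=0,\\
-[Jv,Ju]-[v,u]-J'[Jv,u]+J'[v,Ju]&=0.
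\end{align*}
The two components of the sum give $\nabla_v(Ju)=J\nabla_vu$ and $([v,u]+J[Jv,u])_+=0$. The Cauchy--Riemann operators of $TX$ and $TY$ are $\frac12([v,u]+J[Jv,u])$ and $\frac12([v,u]+J'[J'v,u])$. They therefore equal $\frac12(\nabla_vu\pm J\nabla_{Jv}u)$, respectively. For two sections of $E_-$, the $E_+$-component of the sum of the Nijenhuis identities gives the statement about $L$.
\end{proof}

So along a horizontal disc the bundle $E_-$ has two holomorphic structures with opposite curvatures. The next lemma exploits this.

\begin{lemma}\label{lem:curv}
Let $E$ be a complex vector bundle with a connection near $0\in\CC$, let $h$ be a complex seminorm on $E$ preserved by parallel transport, and let $c\ge0$. Assume that $(1-|\zeta|^2)^ch(u)$ is subharmonic for every local section with $\nabla_{\bar\zeta}u=0$, and for every local section with $\nabla_\zeta u=0$.

{\rm(a)} If $c>0$, then $h=0$.

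{\rm(b)} If $h$ is a norm, then the curvature vanishes at $0$.
\end{lemma}
\begin{proof}
Let $\Theta$ be the value of $[\nabla_{\bar\zeta},\nabla_\zeta]$ at $0$. Trivialize $E$ by parallel transport along radii. Then $h$ is constant, and
$$
\nabla_{\bar\zeta}=\partial_{\bar\zeta}-\tfrac12\zeta\Theta+O(|\zeta|^2),\qquad
\nabla_\zeta=\partial_\zeta+\tfrac12\bar\zeta\Theta+O(|\zeta|^2).
$$
Each of the two equations has local solutions with any given value $u_0$ at $0$. Subtracting solutions multiplied by $\zeta,\zeta^2$ (respectively by $\bar\zeta,\bar\zeta^2$), we obtain solutions $u_0\pm\frac12|\zeta|^2\Theta u_0+O(|\zeta|^3)$. The sub-mean value property gives, for both signs,
$$
h(u_0)\le(1-r^2)^c\,h\big(u_0\pm\tfrac12r^2\Theta u_0\big)+O(r^3).
$$
If $h$ is differentiable at $u_0$, adding the two inequalities yields $c\,h(u_0)\le0$. Such $u_0$ are dense, which proves (a).

If $h$ is a norm, the holonomy lies in its compact group of complex linear isometries, and $i\Theta$ lies in the Lie algebra of this group. So $\Theta$ is diagonalizable with real eigenvalues. Taking an eigenvector for $u_0$, we see that every eigenvalue is zero.
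\end{proof}

The following is the key step.

\begin{lemma}\label{lem:left}
Let $\chi$ be a horizontal disc, and let $f$ be any left inverse of $\chi$, in $X$ or in $Y$. Then $df$ vanishes on $E_-$ along $\chi$.
\end{lemma}
\begin{proof}
For $u\in E_-$ at $\chi(\zeta)$ put
$$
h(u)=\max_f\frac{|df(u)|}{1-|\zeta|^2},
$$
where $f$ runs over the left inverses of $\chi$ in $X$. By Lemma~\ref{lem:sub}, $h(u)$ is the maximum of $\xi(e^{i\theta}u)$ over all $\theta$ and all real functionals $\xi$ supporting the unit ball at $(1-|\zeta|^2)\chi'(\zeta)$. So the left inverses in $Y$ define the same seminorm. By Lemma~\ref{lem:bott}, $(1-|\zeta|^2)h(u)$ is subharmonic for both kinds of holomorphic sections. In view of Lemma~\ref{lem:curv}(a) it remains to show that $h$ is parallel.

Let $u(t)$ be parallel along a regular path in the disc. The function $h(u(t))$ is locally Lipschitz, so it is enough to show that its derivative is zero wherever it exists. The seminorm $h$ is unchanged by reparametrizing $\chi$. We may therefore consider $t=0$ and assume that the path has velocity $v=\chi'(0)$ there. After multiplying $u(t)$ by a unimodular constant, there is $f\in\FF_v$ with $df(u(0))=h(u(0))$. Extend $u(t)$ and $v$ to sections $\tilde u$ of $E_-$ and $\tilde v$ of $E_+$.

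The diffeomorphism $S:TU\to TU$ fixes $v$ and preserves $\kappa$. By Lemma~\ref{lem:sub} there is $g\in\FF_v$ such that $\hat g$ and $\hat f\circ S$ have the same differential at $v$. We evaluate this differential on two curves in $TU$. The curve $v+s\,u(0)$ gives
$$
\tilde u\Re g=-\tilde u\Re f\quad\text{at }\chi(0).
$$
Along the curve obtained by pushing $v$ with the flow of $\tilde u$, a $1$-form $\omega$ has derivative $\tilde u(\omega(\tilde v))-\omega([\tilde u,\tilde v])$. Since $\nabla_v\tilde u=0$, the bracket lies in $E_+$ at $\chi(0)$. So this derivative is the same for $\omega$ and for $\omega\circ S$, and we get
$$
v(\tilde u\Re g)=v(\tilde u\Re f).
$$
Along the path, both $\tilde u\Re f$ and $-\tilde u\Re g$ are at most $h(u(t))$, with equality at $t=0$. Their derivatives at $0$ are opposite. Hence the derivative of $h(u(t))$ at $0$, if it exists, is zero.
\end{proof}

\begin{corollary}\label{cor:flat}
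Both parallel transports preserve $\kappa$. The connection in $E_-$ along a horizontal disc is flat.
\end{corollary}
\begin{proof}
Along a curve tangent to $E_-$, parallel transport turns $\kappa|_{E_+}$ into a locally Lipschitz family of norms $N_s$ on one vector space. Fix $s_0$, and let $u$ be the velocity of the curve at $s_0$. Let $v$ be an extreme point of the unit ball of $N_{s_0}$, and $\chi$ a horizontal disc with $\chi'(0)=v$. Extend $u$ and $v$ to sections $\tilde u$ of $E_-$ and $\tilde v$ of $E_+$ with $\nabla_u\tilde v=0$. By Lemma~\ref{lem:left}, every $f\in\FF_v$ satisfies
$$
u(\tilde v\Re f)=v(\tilde u\Re f)+[\tilde u,\tilde v]_-\Re f=0.
$$
By Lemma~\ref{lem:sub}, $N_s(v)=1+o(|s-s_0|)$.

Every unit vector is a finite convex combination of extreme ones. So $N_s(v)\le N_{s_0}(v)+o(|s-s_0|)$ for all $v$ and all $s_0$, and $N_s$ is constant. Reversing the signs gives the same for the other transport.

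On every holomorphic section of $\chi^*TX$, the function $\kappa=\max|df|/(1-|f|^2)$ is subharmonic, and the same holds for $Y$. The last statement now follows from Lemma~\ref{lem:curv}(b) with $c=0$, applied at each point of the disc.
\end{proof}

\begin{prop}\label{prop:inv}
The distributions $E_+$ and $E_-$ are involutive.
\end{prop}
\begin{proof}
It suffices to treat $E_-$. By Lemma~\ref{lem:bott} the form $L(u,Ju')$ is symmetric, so we have to show that $L(u,Ju)=0$ for $u\in E_-$ at a point $x$.

Let $\chi$ be a horizontal disc through $x$, and let $f$ be a left inverse of it in $X$ or in $Y$. By Corollary~\ref{cor:flat} we can extend $u$ to a section $W$ of $E_-$ near $x$ which is parallel along $\chi$. Put $Z=[W,JW]$. We regard complex functions along $\chi$, such as $Zf$, as vector fields near $0\in\DD$.

Let $H_s$ be a fixed composition of time-$s$ flows of the fields $\pm W$, $\pm JW$. We claim that $f\circ H_s\circ\chi$ stretches the Poincar\'e metric by a factor of at most $1+O(s^3)$. Push a unit vector tangent to $\chi$ along the successive flows, and write it as $v_++v_-$. Let $T$ be the field in use, and let a dot denote the Lie derivative along $T$. The two components of the equation $\dot v_++\dot v_-=0$ give
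$$
\dot v_-=\nabla_{v_+}T+L(T,v_-),\qquad\nabla_Tv_+=-L(T,v_-).
$$
Initially $v_-=0$ and $\nabla_{v_+}W=\nabla_{v_+}JW=0$. Hence $\nabla_{v_+}T=O(s)$ throughout, and the first equation gives $v_-=O(s^2)$. The second equation and Corollary~\ref{cor:flat} give $\kappa(v_+)=1+O(s^3)$. By Lemma~\ref{lem:left}, $df(v_-)=O(s^3)$. Since $|df|\le(1-|f|^2)\kappa$, the claim follows.

We have $Wf=(JW)f=0$ along $\chi$. Take for $H_s$ the flow of $W$, the flow of $JW$, and their commutators in both orders. Then $f\circ H_s\circ\chi=\id+s^2V+O(s^3)$, where $V$ is, respectively,
$$
\tfrac12W^2f,\qquad\tfrac12(JW)^2f,\qquad Zf,\qquad-Zf.
$$
By the claim, the Lie derivative of the Poincar\'e metric along each of these fields is nonpositive. In particular, $Zf$ is a Killing field.

Now let $f$ be a left inverse in $X$, let $g$ be one in $Y$, and put $v=\chi'(0)$. From $(JW)f=i\,Wf$ and $(JW)g=-i\,Wg$ we get
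$$
\big(W^2+(JW)^2\big)f=-iZf,\qquad\big(W^2+(JW)^2\big)g=iZg.
$$
Nonpositivity at the origin in the real direction means that
\begin{equation}\label{eq:signs}
v\big(\Re(iZf)\big)\ge0\ge v\big(\Re(iZg)\big).
\end{equation}
By Lemma~\ref{lem:left}, along $\chi$ we have $\Re(iZf)=(JZ_+)\Re f$ and $\Re(iZg)=(JZ_+)\Re g$. By Lemma~\ref{lem:sub} we can choose $g$ with $d\hat g_v=d\hat f_v$. Then $v(T\Re g)=v(T\Re f)$ for every vector field $T$, so both ends of \eqref{eq:signs} vanish.

Replacing $(\chi,f)$ by $(\chi\circ\mu,\mu^{-1}\circ f)$ with $\mu\in\aut(\DD)$, we obtain the same conclusion at every point near $0$ and in every direction. Thus $iZf$ is a Killing field too. Local Killing fields of the Poincar\'e metric have the form $a+ib\zeta-\bar a\zeta^2$ with $b$ real. It follows that $Zf=0$, and so $df(L(u,Ju))=0$.

Every complex functional of norm one which vanishes on $E_-$ takes the value $1$ at an extreme point of the unit ball of $E_+$. By Lemmas~\ref{lem:sub} and~\ref{lem:hor} it is one of the differentials $df_x$ just considered. Hence $L(u,Ju)=0$.
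\end{proof}

For the global statement we need one more fact.

\begin{lemma}\label{lem:sc}
Every Lempert manifold is simply connected.
\end{lemma}
\begin{proof}
Fix $p\in X$. The function $d(p,\cdot)$ is the maximum of $\rho(0,f)$ over all $f\in\OO(X,\DD)$ with $f(p)=0$. Let $y=\phi(r)$, where $r>0$ and $\phi$ is a complex geodesic with $\phi(0)=p$. If $f$ attains the maximum at $y$, then $f\circ\phi$ is a rotation. So $\rho(0,f)$ has derivative $-1$ along the vector $-(1-r^2)\phi'(r)$.

By Montel's theorem and a partition of unity, there is a smooth vector field on $X\setminus\{p\}$ along which, at each point, every maximizing function has derivative at most $-1/2$. Its flow decreases $d(p,\cdot)$ at rate at least $1/2$. Cut the field off near $p$. Since closed balls are compact, the flow carries any loop into a coordinate ball about $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
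(a) By Proposition~\ref{prop:inv} and the Frobenius theorem, $U$ is locally a smooth product whose factors are tangent to $E_+$ and $E_-$. In such a chart both parallel transports are trivial. By Lemma~\ref{lem:bott} and Corollary~\ref{cor:flat}, the restrictions of $J$ and $\kappa$ to the tangent bundle of either factor do not depend on the other factor. Thus $J=J_+\oplus J_-$ is a product of integrable structures, and $J'=J_+\oplus(-J_-)$. It remains to take holomorphic coordinates $z$ for $J_+$ and $w$ for $J_-$.

(b) We use the rectangle argument from the de Rham decomposition theorem (see \cite{BH}). Let $X_\pm$ be the universal covers of the leaves of $E_\pm$ through a point $p$. Take piecewise smooth paths $\alpha$ and $\beta$ starting at $p$ in the two leaves, with total length $l$. We claim that there is a unique continuous $R:[0,1]^2\to X$ with $R(\cdot,0)=\alpha$ and $R(0,\cdot)=\beta$ which is locally of the form $(z(s),w(t))$ in the product charts of (a).

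By compactness there is $\varepsilon>0$ such that every ball of radius $2\varepsilon$, centred within distance $l$ of $p$, lies in a product chart. Cut $\alpha$ and $\beta$ into arcs shorter than $\varepsilon$, and fill in the small rectangles one after another. By (a), opposite sides of each have equal length. So all sides remain shorter than $\varepsilon$, and all vertices remain within distance $l$ of $p$. This proves existence, and uniqueness is clear.

The same charts serve for all nearby paths. Hence $R(1,1)$ depends only on the homotopy classes of $\alpha$ and $\beta$ in their leaves. This defines a map $\pi:X_+\times X_-\to X$ which is locally a product of compositions of transition maps. It is a local biholomorphism, and a local isometry for the metric $\kappa(v_+)+\kappa(v_-)$. The leaves are complete because $X$ is complete, so $\pi$ is a covering. By Lemma~\ref{lem:sc} it is biholomorphic. The factors $X_\pm$ are holomorphic retracts of $X$, and hence Lempert manifolds.

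By (a), $F\circ\pi:X_+\times\overline{X_-}\to Y$ is an injective local biholomorphism. Its image is complete, hence closed, and so it is all of $Y$.
\end{proof}

\section{The group of isometries and the domains $\bL_n$}
\begin{corollary}
For a Lempert manifold $X$ of dimension $n$, the group $\aut(X)$ has index at most $2^n$ in the group of all isometries.
\end{corollary}
\begin{proof}
The cosets of $\aut(X)$ correspond to the structures $F^*J$. By Proposition~\ref{prop:comm} these commute with one another. Two of them which agree at one point agree everywhere, since the bundles $E_\pm$ have constant rank. At a fixed point the operators $-J\,F^*J$ are commuting complex linear involutions of $\CC^n$, and there are at most $2^n$ of these.
\end{proof}

The bound is attained by the polydisc.

Recall that $\bL_n$ is the image of the Lie ball $L_n$ under the map $\Lambda_n(z)=(z_1^2,z_2,\dots,z_n)$. It is a Lempert domain by \cite{E1}, and $\bL_3$ is biholomorphic to the tetrablock. For these domains rigidity holds already for germs. For $\bL_2$, the symmetrized bidisc, see \cite{E3}.

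\begin{theorem}
Let $n\ge3$. Every isometry from a domain $U\subset\bL_n$ into an $n$-dimensional Lempert manifold is holomorphic or antiholomorphic. In particular, the isometry group of $\bL_n$ is generated by $\aut(\bL_n)$ and $z\mapsto\bar z$.
\end{theorem}
\begin{proof}
The Lie ball is an open orbit of $\SO_0(n,2)$ in the projective quadric
$$
Z_1^2+\dots+Z_n^2=Z_{n+1}^2+Z_{n+2}^2,
$$
with $z$ proportional to $(Z_1,\dots,Z_n)$. The subgroup $G=\SO_0(n-1,2)$ fixing the first basis vector commutes with $z_1\mapsto-z_1$, so it acts on $\bL_n$ (see \cite{GZ}, \cite{E1}).

Let $F$ be the isometry, and fix $x\in U$ with $x_1\ne0$. For $g\in G$ close to the identity, Proposition~\ref{prop:comm} applied to $F\circ g\circ F^{-1}$ shows that $g^*J'$ commutes with $J'$ near $x$. The difference of two distinct commuting complex structures has an eigenvalue of modulus $2$. Since $g^*J'$ is close to $J'$, they are equal. So the vector fields of $G$ preserve $E_+$ near $x$. By Theorem~\ref{thm:main}(a) the subbundle $E_+$ is holomorphic, and it is therefore preserved by all complex linear combinations of these fields.

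Near $x$, the map $\Lambda_n$ identifies $\bL_n$ with a piece of the affine quadric $\{Z_1\ne0\}$. This is the complex sphere $\SO(n+1,\CC)/\SO(n,\CC)$, and the complexified Lie algebra of $G$ acts as $\mathfrak{so}(n+1,\CC)$. The fields vanishing at $x$ act on the tangent space as $\mathfrak{so}(n,\CC)$ acts on $\CC^n$. This action is irreducible for $n\ge3$. Hence $E_+=0$ or $E_+=TU$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main}(a) also applies to $C^1$ maps $U\to Y$ which preserve the Kobayashi--Royden metric, because such maps preserve distances locally. We do not know whether every isometry $U\to Y$ as in Theorem~\ref{thm:main} extends to an isometry of the whole of $X$.
\end{remark}

\end{document}
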